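# Counterexamples to the strong Ramadanov conjecture in every dimension $n\ge 3$

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $n\ge3$ we construct a bounded strictly pseudoconvex domain in $\mathbf C^n$, diffeomorphic to a ball, whose boundary is not spherical although the solution of Fefferman's Monge–Ampère equation is smooth up to the boundary. This disproves the strong Ramadanov (obstruction flatness) conjecture. We also disprove the Szegő version of Ramadanov's conjecture by explicit domains in $\mathbf C^3$.

## 1. Introduction

Let $\Omega\subset\mathbf C^n$ be a bounded strictly pseudoconvex domain with smooth boundary, and let $\rho$ be a defining function, positive inside. By Cheng and Yau [CY], the problem
$$J[u]:=(-1)^n\det\begin{pmatrix}u&u_{\bar k}\\ u_j&u_{j\bar k}\end{pmatrix}=1\ \text{ in }\Omega,\qquad u=0\ \text{ on }\partial\Omega$$
has a unique positive solution with $-\log u$ strictly plurisubharmonic. Its boundary expansion generally contains powers of $\rho^{n+1}\log\rho$ [LM].

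Engliš [E] described the Bergman kernels for the weights $\rho^\alpha e^g$ with $g\in C^\infty(\overline\Omega)$. His motivation was the construction of boundary invariants. For that purpose he proposed replacing $\rho$ by the canonical function $u$, and identified its logarithmic terms as the obstacle [E, §§8.3–8.4]. We address the question of when these terms are absent.

By Lee–Melrose [LM] and Graham [Gr], $u\in C^\infty(\overline\Omega)$ if and only if some smooth defining function satisfies $J[\rho]=1+O(\rho^{n+2})$. The boundary is then called *obstruction flat*. This holds when it is *spherical*, that is, locally CR equivalent to the sphere.

**Strong Ramadanov conjecture** (see [GKLS, Conjecture 1.1]). *If $u\in C^{n+2}(\overline\Omega)$, then $\partial\Omega$ is spherical.*

Ramadanov's original conjecture draws the same conclusion from the absence of a logarithmic term in the Bergman kernel. It has also been stated for the Szegő kernel of Fefferman's invariant surface measure; see [Eb].

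**Previous results.**

- In $\mathbf C^2$, Curry and Ebenfelt proved the strong conjecture for domains with transverse symmetry and for a large neighbourhood of the ball [CE]. Gregorovič, Kossovskiy, Li and Shi proved it for ellipsoids in $\mathbf C^2$, and describe the general case as widely open [GKLS].
- Hirachi, Marugame and Matsumoto showed that obstruction flat domains are the critical points of the total $Q'$-curvature, and that the ball is formally a local maximum [HMM].
- The Bergman and Szegő conjectures hold in $\mathbf C^2$ [Gr, HKN]. In higher dimensions there are local rigidity theorems for circle bundles [LT, LS].
- Compact non-spherical examples were known in complex manifolds: Engliš–Zhang [EZ] for the kernels, and Ebenfelt–Xiao–Xu [EXX] for obstruction flatness. These bound bundles over compact complex manifolds, not domains in $\mathbf C^n$.

**New results.**

**Theorem A.** *For every $n\ge3$ there is a bounded strictly pseudoconvex domain $\Omega\subset\mathbf C^n$ with smooth boundary, with $\overline\Omega$ diffeomorphic to a closed ball, such that $u\in C^\infty(\overline\Omega)$ and $\partial\Omega$ is not spherical. For $n=3$ the domain is complete circular and $SO(3)$-invariant, with real-analytic boundary.*

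On these domains $u$ is a smooth defining function, so [E, Theorem A] applies to the canonical weights $u^\alpha$, $\alpha>-1$.

**Theorem B.** *The Szegő kernel, for Fefferman's measure, of the strictly pseudoconvex domain*
$$\Big\{z\in\mathbf C^3:\ \sum_{j=1}^3(\log|z_j|^2)^2<1\Big\}$$
*has no logarithmic term, although the boundary is nowhere spherical. There are also such domains in $\mathbf C^3$ with boundary diffeomorphic to $S^3\times S^2$.*

We do not settle the strong conjecture for $n=2$, or the Bergman kernel conjecture for $n\ge3$.

**Method.** For circular domains in $\mathbf C^3$, obstruction flatness is the Euler–Lagrange equation of a functional $I$ on Kähler metrics on $\mathbf P^2$. We restrict it to $SO(3)$-invariant metrics. The ball has $I=0$. A second valley, at height $24$, lies at a degenerate end of the space of metrics. A path of height less than $29.3$ joins the two valleys, and a wall of height at least $30$ surrounds them. The mountain pass between them gives the domain.

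Throughout, $K$ denotes varying positive constants, and $X\asymp Y$ means $X/K\le Y\le KX$.

## 2. The obstruction as a gradient

Write $D=i\partial\bar\partial$. On $\mathbf P^2$ let $\omega_0=D\log|z|^2$ and $\omega=\omega_0+D\psi$. If $\psi$ is smooth and $\omega>0$, then
$$\Omega_\psi=\{z\in\mathbf C^3:|z|^2e^{\psi([z])}<1\}$$
is strictly pseudoconvex. Put
$$\langle\alpha,\beta\rangle=\frac{\alpha\wedge\beta}{\omega^2},\qquad \Delta f=2\langle\omega,Df\rangle,\qquad A=-\operatorname{Ric}\omega,\qquad\sigma=2\langle\omega,A\rangle .$$
Let $d\mu$ be the multiple of $\omega^2$ with total mass $\frac12$. Define
$$I(\psi)=\int\Big(-\sigma\Delta\sigma+\tfrac49\sigma^3-3\sigma\langle A,A\rangle\Big)d\mu-33 .$$
If $\operatorname{Ric}\omega=3\omega$, then $I=0$. Finally, set
$$h_1=\tfrac23\sigma,\qquad h_2=\tfrac49\Delta\sigma+\tfrac23\langle A,A\rangle-\tfrac8{27}\sigma^2,$$
$$h_3=\Delta h_2-\sigma h_2+\tfrac43\langle A,D\sigma\rangle-\tfrac8{81}\sigma^3,$$
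$$\mathcal O=\Delta h_3+2\langle A,Dh_2\rangle+\langle Dh_1,Dh_1\rangle .$$
The next statement is an explicit form of the variational principle of [HMM].

**Proposition 1.** *(a) If $\mathcal O=0$, then $\partial\Omega_\psi$ is obstruction flat.*

*(b) $dI(\psi)\chi=-\frac92\int\mathcal O\chi\,d\mu$.*

*Proof.* (a) Write $z=e^\zeta(1,y_1,y_2)$, $s=\zeta+\bar\zeta$ and $\kappa=\log(1+|y|^2)+\psi$. The domain is $\{s+\kappa<0\}$. For large $x=1/\varepsilon$ put
$$h(y,x)=x\kappa+\log\det(\kappa_{j\bar k})+4\log x+h_1\varepsilon+h_2\varepsilon^2+h_3\varepsilon^3 .$$
Define its Legendre transform $\Psi(y,s)$ by $s=-h_x$ and $\Psi=h-xh_x$. Then $s+\kappa=-4\varepsilon+O(\varepsilon^2)$, so $\varepsilon$ is a smooth defining function. With $L=2h_1\varepsilon+3h_2\varepsilon^2+4h_3\varepsilon^3$ we have
$$e^\Psi=e^{L-4}x^4\det(\kappa_{j\bar k}),\qquad -h_{xx}=4\varepsilon^2\big(1-\tfrac14\varepsilon L_\varepsilon\big).$$
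Thus $\rho=e^{(3s-\Psi)/4}$ is also a smooth defining function. It does not depend on the affine chart.

By a Schur complement, the complex Hessian of $\Psi$ in $(y,\zeta)$ has determinant $\det(h_{j\bar k})/(-h_{xx})$. Since $J[\rho]=\rho^4\det\big((-\log\rho)_{z_j\bar z_k}\big)$, it follows that $J[\rho]$ is a positive constant times
$$\frac{(\omega+\varepsilon A+\varepsilon^2Dh_1+\varepsilon^3Dh_2+\varepsilon^4Dh_3)^2/\omega^2}{(1-\frac14\varepsilon\partial_\varepsilon)e^L}.$$
The numerator is $1+\sum m_j\varepsilon^j$, where
$$m_1=\sigma,\quad m_2=\Delta h_1+\langle A,A\rangle,\quad m_3=\Delta h_2+2\langle A,Dh_1\rangle,\quad m_4=\mathcal O .$$
The definitions of the $h_j$ say exactly that
$$e^L=1+\tfrac43m_1\varepsilon+2m_2\varepsilon^2+4m_3\varepsilon^3+O(\varepsilon^4).$$
So the denominator is $1+m_1\varepsilon+m_2\varepsilon^2+m_3\varepsilon^3+O(\varepsilon^5)$, and the quotient is $1+\mathcal O\varepsilon^4+O(\varepsilon^5)$.

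(b) If $\delta\omega=D\chi$, then $\delta A=D\Delta\chi$ and $\delta\sigma=\Delta^2\chi+2\langle A,D\chi\rangle-\sigma\Delta\chi$. The adjoint of $\chi\mapsto\delta\sigma$ is
$$\mathcal Lf=\Delta^2f+2\langle A,Df\rangle-\Delta(\sigma f).$$
The integrals of $-\sigma\Delta\sigma$, $\sigma^3$ and $\sigma\langle A,A\rangle$ therefore have gradients
$$-2\mathcal L\Delta\sigma-2\langle D\sigma,D\sigma\rangle,\qquad 3\mathcal L(\sigma^2)+\Delta(\sigma^3),\qquad \mathcal L\langle A,A\rangle+2\Delta\langle A,D\sigma\rangle .$$
Their combination with coefficients $1,\frac49,-3$ is $-\frac92\mathcal O$. ∎

Let $\mathcal H$ be the set of $SO(3)$-invariant $\psi\in W^{5,2}(\mathbf P^2)$ with $\int\psi\,\omega_0^2=0$ and $\omega>0$. In real dimension four, $W^{5,2}$ embeds compactly in $C^2$, in $W^{4,3}$, and in $W^{3,q}$ for every $q<\infty$. Hence $\mathcal H$ is open in a Hilbert space. After integrating its first term by parts, $I$ is a $C^1$ function on $\mathcal H$.

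**Lemma 2.** *(a) Suppose $\psi_k\in\mathcal H$, $\omega_k\ge\omega_0/K$, and $\psi_k\rightharpoonup\psi$ weakly in $W^{5,2}$. If either $\nabla\sigma_k\to\nabla\sigma$ in $L^2$ or $dI(\psi_k)\to0$, then $\psi_k\to\psi$ strongly.*

*(b) Every critical point of $I$ in $\mathcal H$ is real-analytic and satisfies $\mathcal O=0$.*

*Proof.* (a) Let $T$ be the principal part of $\nabla\Delta^2$ for the limit metric. It has continuous coefficients and injective symbol, so
$$\|\chi\|_{W^{5,2}}\le K(\|T\chi\|_{L^2}+\|\chi\|_{W^{4,2}}).$$
The expression $\nabla\sigma$ is affine in the fifth derivatives of $\psi$. Its other terms converge strongly in $L^2$, by the compact embeddings above. Hence
$$\nabla\sigma_k-\nabla\sigma=T(\psi_k-\psi)+o(1)\quad\text{in }L^2 .$$
The same embeddings give $dI(\psi_k)(\psi_k-\psi)=2\|T(\psi_k-\psi)\|^2+o(1)$, in the $L^2$ norm defined by the first term of $I$. Both claims follow.

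(b) By averaging over $SO(3)$, the point is critical for all variations. In terms of a local potential $\kappa$, give $\partial^j\kappa$ weight $j-2$. The Lagrangian is a polynomial of weight six in $\partial^3\kappa,\partial^4\kappa,\partial^5\kappa$, with coefficients analytic in $\partial^2\kappa$. So the weak equation is
$$\sum_{|\alpha|=|\beta|=5}\partial^\alpha\big(c_{\alpha\beta}(\partial^2\kappa)\,\partial^\beta\kappa\big)=\sum_{2\le|\alpha|\le5}\partial^\alpha f_\alpha .$$
The left side has the symbol of $\Delta^5$. Each $f_\alpha$ has weight $8-|\alpha|$, and contains no fifth derivatives when $|\alpha|=5$.

For $|\alpha|=2,3,4,5$, the function $f_\alpha$ lies respectively in $L^1$, $L^{4/3}$, $L^{2-\epsilon}$, $L^{4-\epsilon}$, for all small $\epsilon>0$. Thus the right side lies in $W^{-5,q}$ for all $q<4$, and elliptic $L^q$ theory gives $\kappa\in W^{5,q}$. Repeating the argument gives this for all $q<\infty$. Schauder theory then gives smoothness, and analytic elliptic regularity gives analyticity [Mo]. Now apply Proposition 1(b). ∎

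## 3. Invariant metrics and an energy identity

We use Stenzel's ansatz [St] and Calabi's momentum coordinate. Define $t\in[0,\infty]$ on $\mathbf P^2$ by $\cosh t=|z|^2/|\sum z_j^2|$. Its level sets are the orbits. In particular $t=0$ is $\mathbf{RP}^2$ and $t=\infty$ is a conic. Off the conic, $\omega_0=D\log\cosh t$.

For a function $f(t)$, the eigenvalues of $Df$ relative to $\omega_0$ are $f_t/\tanh t$ and $f_{tt}\cosh^2t$. To see this, work along the curve $[\cos\zeta:\sin\zeta:0]$, where $t=2|\operatorname{Im}\zeta|$. The reflection $z_3\mapsto-z_3$ makes its tangent and normal directions orthogonal, and $\partial t$ vanishes in the normal direction.

For $\psi\in\mathcal H$ put
$$p=\tanh t+\psi_t,\qquad U=pp_t,\qquad C=\coth t,\qquad E=U/\sinh t,\qquad a=(\log E)_t .$$
Then $p$ increases from $0$ to $1$, $U\asymp p(1-p)$, and $d\mu$ pushes forward to $p\,dp$. Moreover
$$\varphi:=\log(\omega^2/\omega_0^2)=\log(E\cosh^3t),\qquad A=D\log E .$$
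From now on a prime denotes $d/dp$. We obtain
$$t'=p/U,\qquad U'=p(a+C),\qquad\sigma=(pa)'/p,$$
$$I+33=\int_0^1\big(U\sigma'^2+\tfrac49p\sigma^3-3\sigma aa'\big)\,dp. \tag{1}$$

Call a function $a$ on $[0,1]$ a *profile* if
$$a(p)=\frac1p\int_0^pq\,\sigma(q)\,dq,\qquad a(1)=-3,\qquad\|a\|^2:=\int_0^1p(1-p)\sigma'^2\,dp<\infty .$$
By Cauchy–Schwarz,
$$|\sigma|\le K(1+\|a\|)\,\big|\log\big(p(1-p)\big)\big|^{1/2}. \tag{2}$$
Every $\psi\in\mathcal H$ has a profile. The endpoint conditions hold because $\varphi$ is bounded and $\varphi_t=a+3\tanh t$.

For any profile define
$$P(p)=\int_0^pq(a+1)\,dq,\qquad\eta=-P(1),\qquad V=P+\eta p^2 .$$
If the profile comes from a metric, then
$$U=P+R,\qquad R(p)=\int_0^pq(C-1)\,dq,\qquad R(1)=\eta>0 .$$
Since $C$ decreases, so does $R/p^2$. Hence
$$\eta p^2\le R\le\eta,\qquad U\ge V,\qquad C-1\le 2R/p^2. \tag{3}$$

Suppose now that $0<\eta<1$, and put $c=1+2\eta$. Define functions $\theta,g,k,w$ by
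$$V=p^2\theta,\qquad\theta=\tfrac c2+pg,\qquad k=pg',\qquad w=p^2g'' .$$
Then
$$a=p(3g+k),\qquad\sigma=6g+6k+w,\qquad g(1)=-\tfrac12-\eta,\qquad k(1)=-\tfrac32+3\eta .$$
Introduce a variable $x\in[0,\infty)$ and functions $v(x),\Phi(x)$ by
$$\frac1p=1+\ell x,\qquad\ell=\frac{4(1-\eta)}c,\qquad v=-\frac{2pw}c,\qquad\Phi=\frac{2V}{c\ell^2p^4}.$$
They satisfy
$$\Phi_{xx}=2-v,\qquad\Phi(0)=0,\qquad\Phi_x(0)=1. \tag{4}$$
So $\Phi$ is determined by $v$. Set
$$G(v)=\int_0^\infty\big(\Phi v_x^2+6v^2-\tfrac49v^3\big)dx,$$
$$M=\int_0^\infty v^2dx,\qquad Q=\int_0^\infty\big((x+x^2)v_x^2+6v^2\big)dx .$$
These are finite for every such profile. By (2) and dominated convergence, $\eta$ is continuous on $\mathcal H$, and $M$ is continuous where $\eta<1$.

**Proposition 3.** *Let $b=\frac12(1+2\eta)^2(1-\eta)\in(0,1]$. For $\psi\in\mathcal H$ with $\eta<1$,*
$$I=48(1-b)+b\,G(v)+Z,\qquad Z:=\int_0^1(R-\eta p^2)\,\sigma'^2\,dp\ \ge0. \tag{5}$$

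*Proof.* Write $U=V+(R-\eta p^2)$ in (1). Direct expansion, using $pg'=k$, $pk'=k+w$ and $\theta'=g+k$, gives
$$V\sigma'^2+\tfrac49p\sigma^3-3\sigma aa'=\theta\big((pw)'\big)^2+3cw^2+\tfrac49pw^3+B',$$
where
$$B=p\theta(48k^2+24kw+5w^2)-p^2(33g^3+33g^2k+27gk^2+3k^3).$$
The first three terms on the right integrate to $(c/2)^3\ell\,G(v)=b\,G(v)$.

By (2), the functions $g,k,w$ grow at most logarithmically at the endpoints. Thus $B(0)=0$. Since $\theta=O(1-p)$, the values of $g(1)$ and $k(1)$ give
$$B(1)=33+24(1-2\eta)^2(1+\eta)=33+48(1-b).\qquad∎$$

## 4. The wall

We use the sharp Gagliardo–Nirenberg inequality of del Pino and Dolbeault [DD]. On $\mathbf R^2$, the quotient $\|f\|_3\big/\big(\|\nabla f\|_2^{1/6}\|f\|_{5/2}^{5/6}\big)$ is maximized by $f=(1+|y|^2)^{-2}$.

For $f=v(|y|^2)$ and $X=\int_0^\infty xv_x^2\,dx$, this reads
$$\int|v|^3\le\tfrac45(5X)^{1/4}\int|v|^{5/2}.$$
Since $(\int|v|^{5/2})^2\le M\int|v|^3$, we get $\int|v|^3\le\frac{16}{25}M\sqrt{5X}$. Hence, for every $\alpha>0$,
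$$\tfrac49\int|v|^3\le\alpha X+0.102\,M^2/\alpha. \tag{6}$$

**Lemma 4.** *Suppose $M\le7$.*

*(a) $\Phi\asymp x+x^2$, $\ G(v)\ge\frac{30}7M$, and $Q\le K(1+G(v))$.*

*(b) If $G(v)\le12$, then $G(v)\ge\frac25Q$, and $s\frac d{ds}G(sv)\ge\frac12G(sv)$ for $0\le s\le1$.*

*Proof.* By (4) and Cauchy–Schwarz, $|\Phi-x-x^2|\le\sqrt{Mx^3/3}$. Therefore
$$|\Phi-x-x^2|\le\sqrt{M/12}\,(x+x^2),\qquad\Phi\ge(1-M/12)\,x .$$
Taking $\alpha=1-M/12\ge\frac5{12}$ in (6) gives $G\ge(6-1.7136)M\ge\frac{30}7M$. Taking half this $\alpha$ gives $G\ge\frac12\int\Phi v_x^2-K$. This proves (a).

If $G\le12$, then $M<3$. So $\Phi\ge\frac12(x+x^2)$ and $\Phi\ge\frac34x$, whence $\Phi\ge\frac25(x+x^2)+\frac3{20}x$. Taking $\alpha=\frac3{20}$ gives
$$G\ge\tfrac25\int(x+x^2)v_x^2+3.9M\ge\tfrac25Q .$$
Finally, $G(sv)=s^2Q-s^3(Q-G(v))$ and $Q-G(v)\le\frac35Q$. This gives the last claim. ∎

Define the open set
$$\mathcal W=\{\psi\in\mathcal H:\ \eta<1,\ M<7\}.$$
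By (5) and Lemma 4, $I\ge48(1-b)+30b\ge30$ where $M=7$. Also $I\ge48(1-b)$ on $\mathcal W$, and $b\to0$ as $\eta\to1$. Consequently,
$$\text{a path in $\mathcal H$ that starts in $\mathcal W$ and has $I<30$ stays in $\mathcal W$.} \tag{7}$$

We record some estimates for profiles with $M\le7$ and $0<\eta\le\eta^*<1$. The constants depend only on $\eta^*$. The profile with $v=0$ is
$$a_\eta=-3p+6(1-2\eta)\,p(1-p),\qquad\text{with }\ \sigma_\eta'=-18(1-2\eta).$$
We have $\int_0^1w^2dp\le K$ and $(g-g_\eta)''=w/p^2$, with zero Cauchy data at $p=1$. Cauchy–Schwarz gives
$$|a-a_\eta|\le K\sqrt{p(1-p)},\qquad|P-P_\eta|\le Kp^{5/2}(1-p)^{3/2}. \tag{8}$$
Hardy's inequality gives $\int_0^1k^2dp\le K$. Since $p\sigma'=12k+5w+(pw)'$, Lemma 4(a) yields
$$V\asymp p^2(1-p),\qquad\int_0^1V\sigma'^2\,dp\le K(1+Q). \tag{9}$$
By (8), we can fix $p_1\in(0,\frac12)$, depending only on $\eta^*$, such that
$$|a|\le\tfrac12,\qquad\tfrac14p^2\le P\le\tfrac34p^2\qquad\text{on }[0,p_1]. \tag{10}$$

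## 5. From profiles to metrics

Put $N=U(C-1)=Ee^{-t}$ and $E_0=E|_{t=0}$. Then
$$N(0)=E_0,\qquad N'=(a-1)R',\qquad UR'=pN. \tag{11}$$
For a metric we have $N(1)=0$, so $E_0=\int_0^1(1-a)R'\,dp$.

**Lemma 5.** *Every profile with $0<\eta<1$ and $M\le7$ comes from a unique $\psi\in\mathcal H$, which depends continuously on the profile. If $\eta$ lies in a compact subset of $(0,1)$, then $\omega\asymp\omega_0$ uniformly. If in addition $\|a\|$ is bounded, then so is $\|\psi\|_{W^{5,2}}$.*

*Proof. Uniqueness.* For two solutions put $y=t_2-t_1$ and $r=R_2-R_1$, as functions of $p$. Then
$$(yr)'=-\frac{pr^2}{U_1U_2}+py\,(C_2-C_1).$$
Both terms are nonpositive, and $yr\to0$ at both endpoints. So $y=r=0$.

*Existence.* For $E_0>0$ solve
$$\log E(t)=\log E_0+\int_0^ta(p)\,d\tau,\qquad p(t)^2=2\int_0^tE\sinh\tau\,d\tau .$$
For small $t$ this is a contraction in $\log E$, because $pa'$ is bounded near $0$. Continue the solution by the system $t'=p/(P+R)$, $R'=p(\coth t-1)$, as long as $U=P+R>0$.

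Say that $E_0$ *overshoots* if $p$ reaches $1$ at a finite $t$, or equivalently if $U>0$ on $(0,1]$. This is an open condition. It holds for large $E_0$, since $a$ is bounded.

For an overshooting solution $R(1)>\eta$, so $R\ge\eta p^2$ and $U\ge V$. By (10) and (11), $\eta p_1^2\le R(p_1)\le2E_0$. So the infimum of the overshooting values is positive. By continuous dependence, the solution for this infimum exists on $[0,1)$ and has $U\ge V$. It cannot overshoot, so $U(1)=0$. Hence $R(1)=\eta$, and $t\to\infty$ as $p\to1$. Moreover
$$\tfrac12p_1^2\,\eta\le E_0\le K\eta. \tag{12}$$
Define $\psi$, with mean zero, by $\psi_t=p-\tanh t$.

*Regularity.* The following bounds are uniform for $\eta$ in a compact subset of $(0,1)$. By (12), the value of $p$ at $t=1$ is bounded below. By (9), $p_t\ge p(1-p)/K$. So $1-p$ decays exponentially in $t$.

By (8), $\varphi_t=a+3\tanh t$ is then integrable, and $\varphi$ is bounded. The eigenvalues of $\omega$ relative to $\omega_0$ satisfy
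$$\lambda_1^2=\frac1{\tanh^2t}\int_0^te^\varphi\,d(\tanh^2\tau),\qquad\lambda_1\lambda_2=e^\varphi .$$
Thus $\omega\asymp\omega_0$ and $1-p\asymp e^{-2t}$. Using (8) again, $|\nabla\varphi|\asymp|\varphi_t|\cosh t\le K$.

It follows that $\lambda_1,\lambda_2$ are Lipschitz on $\mathbf P^2$. They agree on $\mathbf{RP}^2$. The eigenspace splitting is smooth off $\mathbf{RP}^2$, with gradient $O(1/t)$ near it. Hence $\omega$ is Lipschitz, and $\psi\in W^{3,q}$ for all $q<\infty$.

Since $\|a\|<\infty$, we have $\sigma\in W^{1,2}\subset L^4$. The equations
$$\Delta\varphi=\sigma+6\langle\omega,\omega_0\rangle,\qquad(\omega_0+D\psi)^2=e^\varphi\omega_0^2$$
hold weakly on all of $\mathbf P^2$, because $\varphi$ is Lipschitz and the singular orbits have codimension two. Apply linear elliptic estimates alternately to the first equation and to derivatives of the second. This gives successively $\varphi\in W^{2,4}$, $\psi\in W^{4,4}$, $\varphi\in W^{3,2}$ and $\psi\in W^{5,2}$, with bounds.

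*Continuity.* Suppose $\|a_k-a\|\to0$. The bounds and uniqueness give $\psi_k\rightharpoonup\psi$. Also $\int U_k\sigma_k'^2\to\int U\sigma'^2$, so $\nabla\sigma_k\to\nabla\sigma$ in $L^2$. Apply Lemma 2(a). ∎

We now identify these profiles with their metrics. The profile $a_{1/2}=-3p$ is that of $\omega_0$.

**Lemma 6.** *For $0<\eta\le\frac12$ we have $I(a_\eta)<29.3$ and $I(a_\eta)\le24+240\eta$.*

*Proof.* Here $-3\le a_\eta\le1$. So $N\le E_0\le4\eta$, and $P\ge0$ on $[0,\frac12]$. On that interval $RR'\le UR'\le4\eta p$, so $R\le2\sqrt\eta\,p$. Together with $R\le\eta$, this gives $\int_0^1R\le\eta-\frac14\eta^{3/2}$. By (5),
$$I(a_\eta)\le(1-2\eta)^2\big(24+240\eta-81\eta^{3/2}\big).$$
By convexity, $\eta^{3/2}\ge\frac\eta2-\frac1{54}$. The arithmetic–geometric mean inequality now gives
$$I(a_\eta)\le50(1-2\eta)^2(0.51+4\eta)\le50\,(2.51/3)^3<29.3 .\qquad∎$$

## 6. The degenerate end

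As $\eta\to0$ the orbit $\mathbf{RP}^2$ collapses. We show that this end is a valley, and that minimax paths can be kept away from it. For a profile $a$ put
$$a^{(s)}=a_\eta+s(a-a_\eta),\qquad0\le s\le1 .$$
This keeps $\eta$ fixed and replaces $v$ by $sv$.

**Lemma 7.** *Uniformly for small $\eta$ and $M\le7$:*

*(a) $\eta-R(p)\le K\eta^{5/4}p^{-1/2}$;*

*(b) $|R^{(s_2)}-R^{(s_1)}|\le K\eta^{1/40}\,|s_2-s_1|\,U^{(s_1)}$.*

*Proof.* (a) On $[0,p_1]$, by (10) and (11),
$$(\log N)'=\frac{(a-1)p}U\le-\frac p{2(\eta+p^2)} .$$
With (12), this gives $N\le K\eta^{5/4}p^{-1/2}$ there. On the same interval $R(p_1)-R(p)\le2N(p)$. Finally, $\eta-R(p_1)\le C(p_1)-1\le KN(p_1)$.

(b) Use subscripts $1,2$ for the two solutions. Put $d=|s_2-s_1|$, $r=R_2-R_1$ and $\delta P=P_2-P_1$. By (8),
$$|\delta P|\le Kd\,p^{5/2}(1-p)^{3/2}.$$

*Step 1: $|t_2-t_1|\le Kd$.* Let $\gamma(p)=\int_0^pq\,\delta P/(U_1U_2)\,dq$. By (3) and (9), $|\gamma|\le Kd$. The function $Y=t_2-t_1+\gamma$ satisfies $Y(0)=0$ and $Y'=-pr/(U_1U_2)$.

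If $Y$ exceeded $\sup|\gamma|$ somewhere, there would be a point with $Y>\sup|\gamma|$ and $r<0$. From that point on, $Y$ would increase, $t_2>t_1$, and $r'=p(C_2-C_1)<0$. This contradicts $r(1)=0$. The claim follows by symmetry.

*Step 2: the range $p\ge p_*:=\eta^{9/20}$.* Here $C_j-1\le2\eta^{1/10}$, by (3). Since $\frac d{dt}\log(C-1)=-(C+1)$, Step 1 gives $|r'|\le Kd\,R_1'$. Integrating from $p$ to $1$ gives $|r|\le Kd(\eta-R_1)$.

On $[p_*,p_1]$, part (a) gives $\eta-R_1\le K\eta^{1/40}R_1$, and $R_1\le U_1$. On $[p_1,1]$ we have $\eta-R_1\le\eta(1-p^2)\le K\eta U_1$. This proves (b) for $p\ge p_*$.

*Step 3: the range $p\le p_*$.* Since $a(0)=0$, we have $E=E_0(1+o(t))$ as $t\to0$. Hence
$$R=\sqrt{E_0}\,p-\tfrac12p^2+o(p^2).$$
So $R_2/R_1$ is continuous on $[0,p_*]$. Let $\Lambda$ be its maximum. By symmetry, and because $R_1\le U_1$, it suffices to prove $\Lambda-1\le Kd\eta^{1/40}$.

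Suppose $\Lambda>1$. The expansion shows that the maximum is not attained at $0$. If it is attained at $p_*$, Step 2 gives the bound.

At an interior maximum, $R_2=\Lambda R_1$, $R_2'=\Lambda R_1'$ and $R_2''\le\Lambda R_1''$. Using $C'=-(C^2-1)p/U$, we get
$$C_2-1=\Lambda(C_1-1),\qquad (C_2+1)\,U_1\ge(C_1+1)\,U_2 .$$
Substituting $U_j=P_j+R_j$ gives
$$(\Lambda-1)\big(2R_1-(C_1-1)P_1\big)\le(C_1+1)\,|\delta P| .$$
By (3) and (10), the second factor on the left is at least $R_1/2$. Also $R_1\ge\eta p^2/(2p_*^2)$, by (a) and the monotonicity of $R_1/p^2$. Therefore
$$\Lambda-1\le\frac{4|\delta P|}{p^2}+\frac{4|\delta P|}{R_1}\le Kd\big(p_*^{1/2}+p_*^{5/2}/\eta\big)\le Kd\,\eta^{1/8}.\qquad∎$$

**Proposition 8.** *(a) If $\psi\in\mathcal W$ and $\eta$ is small enough, then $I(\psi)\ge24+\eta$.*

*(b) Let $\delta>0$. If $\eta$ is small enough, then every $a\in\mathcal W$ with this $\eta$ and $I(a)\le29.5$ satisfies*
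$$I(a^{(s)})\le\max\{I(a),\,24+\delta\}\qquad(0\le s\le1).$$

*Proof.* Note that $48(1-b)=24-72\eta+96\eta^3$, and that $b\to\frac12$ as $\eta\to0$.

(a) Otherwise there is a sequence with $\eta\to0$ and $bG+Z\le73\eta$. Then $Q\to0$ by Lemma 4. Hence $\sigma'=12g'+6w/p+w'$ tends to $-18$ in $L^2_{\rm loc}(0,1)$. By Lemma 7(a), $R/\eta\to1$ locally uniformly. The integrand of $Z$ is nonnegative, so
$$\liminf Z/\eta\ge324\int_0^1(1-p^2)\,dp=216 .$$
This contradicts $Z\le73\eta$.

(b) For small $\eta$, (5) gives $G(v)\le12$, so Lemma 4(b) applies. Regard all quantities as functions of $s$. We have
$$s\,\partial_s(\sigma'^2)=2\sigma'(\sigma'-\sigma_\eta')\ge\sigma'^2-324 .$$
By (9), $\int U\sigma'^2\le Z+K$. Lemma 7(b) then shows that $Z$ is Lipschitz in $s$, and that almost everywhere
$$s\,\partial_sZ\ge Z-324\eta-K\eta^{1/40}(Z+1).$$
Combining this with Lemma 4(b), we obtain, for small $\eta$,
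$$s\,\partial_sI\ge\tfrac12(bG+Z)-K\eta^{1/40}\ge\tfrac12(I-24)-K\eta^{1/40}.$$
So for small $\eta$, the energy increases in $s$ wherever it exceeds $24+\delta$. ∎

## 7. Proof of Theorem A

**The minimax level.** Fix $\eta_1\in(0,\frac12)$ for which Proposition 8(a) holds, and put $\delta=\eta_1/2$. Choose $\eta_0<\eta_1$ so small that Proposition 8(b) holds at $\eta=\eta_0$ and $I(a_{\eta_0})\le24+\delta$.

Let $m$ be the infimum of $\max I$ over continuous paths in $\mathcal H$ from $a_{\eta_0}$ to $a_{1/2}$. Lemma 6 gives $m<29.3$. By (7), a path with $\max I<30$ stays in $\mathcal W$, and it must cross $\eta=\eta_1$. Thus
$$24+\eta_1\le m<29.3 .$$
In particular, $m$ exceeds the energy at both endpoints.

**Compactness.** Consider a path with $\max I\le29.5$. Let $a$ be its last point with $\eta=\eta_0$. Replace the part before $a$ by the segment $a^{(s)}$. By Proposition 8(b), this does not increase the maximum. So there are paths with maxima tending to $m$ that lie in
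$$\mathcal K=\{\psi\in\mathcal W:\ \eta\ge\eta_0,\ I\le29.5\}.$$

On $\mathcal K$, (5) and Lemma 4 keep $\eta$ away from $1$ and bound $G$, $Q$ and $Z$. By (9), $\int U\sigma'^2$ is bounded. Lemma 5 gives $\omega\asymp\omega_0$, and hence $U\asymp p(1-p)$, uniformly. So $\|a\|$ is bounded, and $\mathcal K$ is bounded in $W^{5,2}$. A neighbourhood of $\mathcal K$ of fixed radius lies in $\mathcal H$ and has $\omega\ge\omega_0/K$.

We use the quantitative form of the Ambrosetti–Rabinowitz mountain pass principle [Wi, Theorem 2.8]. If a path has $\max I\le m+\epsilon$ with $\epsilon$ small, then within distance $2\sqrt\epsilon$ of it there is a point with $|I-m|\le2\epsilon$ and $\|dI\|\le8\sqrt\epsilon$. The proof uses $I$ only in that neighbourhood.

We obtain a bounded sequence $\psi_k$ with $\omega_k\ge\omega_0/K$, $I(\psi_k)\to m$ and $dI(\psi_k)\to0$. By Lemma 2, a subsequence converges to a real-analytic $\psi$ with $\omega>0$, $\mathcal O=0$ and $I(\psi)=m>24$. By Proposition 1(a), the domain $\Omega=\Omega_\psi\subset\mathbf C^3$ has $u\in C^\infty(\overline\Omega)$. A radial map identifies $\overline\Omega$ with the closed ball.

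**The boundary is not spherical.** The Chern–Moser tensor of the circle bundle $\partial\Omega$ is the Bochner tensor of $\omega$ [We]. A compact Kähler manifold with vanishing Bochner tensor is locally symmetric [Br]. So if $\partial\Omega$ were spherical, the Ricci form would be parallel. It would then equal $3\omega$, the harmonic form in its class. This would give $I(\psi)=0$, a contradiction.

**Higher dimensions.** We use the Hartogs construction of Forelli–Rudin and Ligocka recalled in [E]. For $n>3$ put
$$\tilde u(z,\zeta)=u(z)-|\zeta|^2,\qquad\Omega_n=\{(z,\zeta)\in\Omega\times\mathbf C^{n-3}:\tilde u>0\}.$$
Since $u$ is a smooth defining function, so is $\tilde u$. A Schur complement gives $J[\tilde u]=J[u]=1$. The function
$$-\log\tilde u=-\log u-\log(1-|\zeta|^2/u)$$
is plurisubharmonic. As $J[\tilde u]=1$, it is strictly so, and $\Omega_n$ is strictly pseudoconvex. Hence $\tilde u$ is the Cheng–Yau solution of $\Omega_n$, and it is smooth up to the boundary. Rescaling the fibres shows that $\overline{\Omega}_n$ is diffeomorphic to the closed ball.

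Suppose $\partial\Omega_n$ were spherical. Being compact and simply connected, it would be CR equivalent to the sphere, and $\Omega_n$ would be biholomorphic to the ball [BS]. A nonempty fixed point set of an automorphism of the ball is an affine slice. Applying this to $\zeta\mapsto-\zeta$ would make $\Omega$ biholomorphic to the ball of $\mathbf C^3$. By Fefferman's extension theorem [F], $\partial\Omega$ would be spherical, a contradiction. ∎

## 8. Proof of Theorem B

Fefferman's surface measure $d\nu$ is defined, up to a constant, by $d\nu\wedge d\rho=J[\rho]^{1/(n+1)}dV$. Under a biholomorphism $f$ it transforms with the factor $|\det f'|^{2n/(n+1)}$.

**The Reinhardt domain.** Put $x_j=\log|z_j|^2$ and $\beta=(\frac34,\frac34,\frac34)$. In logarithmic coordinates the domain is the tube over the ball $|x|<1$. By symmetry and the transformation law,
$$d\nu=\text{const}\cdot e^{\beta\cdot x}\,dS(x)\,d\arg z_1\,d\arg z_2\,d\arg z_3 .$$
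The monomials $z^\alpha$, $\alpha\in\mathbf Z^3$, form an orthogonal basis of the Hardy space. With $\xi=\alpha+\beta$, their squared norms are a constant times $\sinh|\xi|/|\xi|$. So the Szegő kernel is
$$S(z,z)=\text{const}\cdot e^{-\beta\cdot x}\sum_{\xi\in\mathbf Z^3+\beta}\frac{|\xi|}{\sinh|\xi|}\,e^{\xi\cdot x}.$$
Replacing $1/\sinh|\xi|$ by $2e^{-|\xi|}$ changes the sum by a function analytic for $|x|<3$.

For $y\in\mathbf C^3$ with $|\operatorname{Re}y|<\lambda$ we have
$$\int_{\mathbf R^3}e^{-\lambda|\xi|+\xi\cdot y}\,d\xi=\frac{8\pi\lambda}{(\lambda^2-y\cdot y)^2}.$$
Differentiate at $\lambda=1$ and apply Poisson summation. With $q_k=\sum_j(x_j-2\pi ik_j)^2$, this gives
$$\sum_{\xi\in\mathbf Z^3+\beta}|\xi|\,e^{-|\xi|+\xi\cdot x}=8\pi\sum_{k\in\mathbf Z^3}e^{2\pi ik\cdot\beta}\frac{3+q_k}{(1-q_k)^3}.$$
We have $\operatorname{Re}(1-q_k)=1-|x|^2+4\pi^2|k|^2$. So the terms with $k\ne0$ are holomorphic and $O(|k|^{-4})$ on a fixed complex neighbourhood of $\{|x|\le1\}$. Hence
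$$S(z,z)=\text{const}\cdot e^{-\beta\cdot x}\,\frac{3+|x|^2}{(1-|x|^2)^3}+(\text{a function real-analytic near the closure}).$$
There is no logarithmic term.

The boundary is locally homogeneous, and locally equivalent to
$$\operatorname{Re}\zeta_3=\tfrac12|\operatorname{Re}\zeta|^2+\tfrac18|\operatorname{Re}\zeta|^4+O(|\zeta|^6),\qquad\zeta=(\zeta_1,\zeta_2).$$
This equation is rigid and has no cubic terms. So the Chern–Moser tensor at $0$ is the trace-free part of the term of bidegree $(2,2)$ [CM]. That term is a multiple of $|\zeta_1^2+\zeta_2^2|^2+2|\zeta|^4$, which is not divisible by $|\zeta|^2$. Thus the tensor vanishes nowhere.

**Simply connected examples.** On $SL(2,\mathbf C)$ write $\operatorname{tr}(gg^*)=2\cosh t$, and consider the strictly pseudoconvex domain $\{t<r\}$. Its boundary is an orbit of $SU(2)\times SU(2)$, diffeomorphic to $S^3\times S^2$. Fefferman's measure for the invariant holomorphic volume form is the invariant measure on this orbit.

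By Schur orthogonality, applied to the irreducible representations of dimensions $k=1,2,\dots$,
$$S(g,g)=\frac{\text{const}}{\sinh t}\sum_{k\ge1}k^2\,\frac{\sinh kt}{\sinh kr}.$$
Near $t=r$ the sum differs by an analytic function from
$$\sum_{k\ge1} k^2y^k=\frac{y(1+y)}{(1-y)^3},\qquad y=e^{t-r}.$$
Again there is no logarithmic term.

Ahern and Rudin [AR] gave a real-analytic totally real embedding of $S^3=SU(2)$ in $\mathbf C^3$. For small $r$, its complexification embeds a neighbourhood of $\{t\le r\}$ biholomorphically in $\mathbf C^3$. The domain is simply connected, so the Jacobian has a holomorphic logarithm. The Szegő kernel therefore changes only by a smooth positive factor.

The boundary is compact, simply connected and not diffeomorphic to a sphere, so it is not spherical [BS]. By homogeneity it is nowhere spherical. ∎
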